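# King's weak closure conjecture for joinings is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** King asked in 1986 whether every ergodic self-joining of a rank-one transformation is a weak limit of off-diagonal joinings. We show that the answer is no, even for weakly mixing transformations. Every flat-roof rank-one transformation has a three-point extension that is a counterexample, and the offending joining is two-to-one. We also show that the answer is yes for all joinings that are relatively weakly mixing over a coordinate, which extends King's weak closure theorem. It is also yes for all ergodic self-joinings when the cutting numbers are bounded, with no condition on the spacers.

## 1. Introduction

All transformations are invertible and preserve a nonatomic standard probability measure. A *tower* $(B,h)$ for $(X,\mu,T)$ is a family of disjoint *levels* $B,TB,\dots,T^{h-1}B$. It *$\varepsilon$-approximates* a finite partition if there are atoms $P_i$, not necessarily distinct, with $\sum_i\mu(T^iB\cap P_i)>1-\varepsilon$.

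The transformation has *rank one* if there are towers $(B_n,h_n)$ that eventually $\varepsilon$-approximate each finite partition, for each $\varepsilon>0$. It has *flat roof* if the towers can also be chosen with $\mu(B_n\setminus T^{-h_n}B_n)=o(\mu(B_n))$. Rank-one transformations are ergodic, have simple spectrum, and can be built by cutting and stacking [Fe].

A *self-joining* is a $T\times T$-invariant measure with both marginals $\mu$. The *off-diagonal* $\Delta_k$ is the law of $(x,T^kx)$. Joinings converge *weakly* if they converge on measurable rectangles.

**King's question** [K86, p. 382]. *Is every ergodic self-joining of a rank-one transformation a weak limit of off-diagonals?*

The question is repeated in [R12] and [KL], and Chaika and Robertson [CR] record it as open. The best previous results are the following.

* The answer is yes for graphs of transformations commuting with $T$. This is King's *weak closure theorem* [K86]. Its analogue for $\mathbb Z^2$-actions is false [DK].
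* The answer is yes if $T$ has flat roof, as a generic transformation does (King [K01]; see also [JRR], [C]).
* For every ergodic self-joining $\nu$, some limit of off-diagonals dominates $\frac12\nu$ (Ryzhikov; see [R93], [JRR]).
* The only ergodic self-joinings are $\mu\times\mu$ and the $\Delta_k$ if $T$ is mixing [K88], partially mixing [KT], or a non-rigid totally ergodic construction with bounded cuts and bounded spacers [R12]. Chaika and Robertson [CR] showed that mild mixing does not suffice for this.

Our main result answers the question negatively. Put $G=\operatorname{Sym}(\mathbb Z/3)$.

**Theorem A.** *Let $(Y,m,S)$ be any flat-roof rank-one transformation. Give $X=Y\times\mathbb Z/3$ the product $\mu$ of $m$ and the uniform measure, and call $a$ the colour of the point $(y,a)$. There is a measurable $\varphi:Y\to G$ such that $T(y,a)=(Sy,\varphi(y)a)$ has the following properties.*

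1. *$T$ has rank one, and it is weakly mixing if $S$ is.*
2. *For every $k\in\mathbb Z$, the points $x$ and $T^kx$ have the same colour with probability at least $1/40$.*
3. *The self-joining $\nu=\int\frac16\sum_{a\ne b}\delta_{((y,a),(y,b))}\,dm(y)$ is ergodic.*

*Under $\nu$ the two colours always differ. Hence $\nu$ is not a weak limit of off-diagonals, nor of their convex combinations.*

One can take for $S$ any odometer. For a weakly mixing $S$, alternate Chacon stages with stages that have more and more columns and no spacers.

We complement Theorem A with two positive results. A self-joining $\nu$ is *relatively weakly mixing* if its relatively independent square $\nu\times_X\nu$ over the first coordinate is ergodic. Graph joinings are the simplest examples.

**Theorem B.** *Every relatively weakly mixing self-joining of a rank-one transformation is a weak limit of off-diagonals.*

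**Theorem C.** *Let $T$ be built by cutting and stacking, with cutting numbers $r_n\ge2$ and arbitrary spacers of finite total measure. Suppose that for some $R$ the sequence $(r_n)$ contains arbitrarily long runs of terms at most $R$. Then every ergodic self-joining of $T$ is a weak limit of off-diagonals.*

The idea behind Theorem A is that one word can be closed up, after a few changes, into two cyclic words of lengths $3p$ and $3p+3$. In each, rotation by a third of the length changes every letter. However, no single shift does this in both. A system made of long runs of the two cyclic words has one large tower, yet no power of it can imitate $\nu$. We repeat this at infinitely many scales, using random relabellings to keep the scales from interfering.

Section 2 proves Theorem A. Sections 3–5 are independent of it and prove Theorems B and C.

## 2. The counterexample

### 2.1. Two cyclic words

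Let $u,v:\mathbb Z\to\mathbb Z/3$ have period $6$, with values at $0,\dots,5$ given by
$$u=(0,1,0,1,0,2),\qquad v=(1,2,2,2,2,1).$$
For every $j$, the three letters $u(j-1),u(j),v(j)$ are distinct.

Let $p$ be a positive multiple of $6$. For $e\in\{0,1\}$ put $p_e=p+e$, and let $z^e$ be the sequence of period $3p_e$ with
$$z^e(j)=\begin{cases}u(j),&0\le j<p_e,\\ v(j),&p_e\le j<2p_e,\\ u(j-1),&2p_e\le j<3p_e.\end{cases}$$
Let $d_e(q)$ be the density of $\{j:z^e(j+q)=z^e(j)\}$.

**Lemma 1.**

(a) *For all $j$ and $e$, the map $\pi^e_j(a)=z^e(j+ap_e)$ is a permutation of $\mathbb Z/3$.*

(b) *$z^0(j)=z^1(j)$ for all $j\in[0,3p)\setminus\{p,2p,2p+1\}$.*

(c) *$d_0(q)+d_1(q)\ge\frac1{18}-\frac1p$ for every $q\in\mathbb Z$.*

*Proof.* For (a) it suffices to take $0\le j<p_e$. The three values are then $u(j)$, $v(j+e)$ and $u(j+2e-1)$, which are distinct. Part (b) is immediate.

For (c), we show that $d_e(q)<\frac1{18}-\frac1p$ forces $3\mid q$ when $e=0$, and forces $3\nmid q$ when $e=1$. Neither $d_e(q)$ nor divisibility by $3$ changes under $q\mapsto-q$ or $q\mapsto q+3p_e$. So assume $0\le q\le3p_e/2$.

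Write $I_i=[ip_e,(i+1)p_e)$. An interval of at least $p_e/2$ integers contains at least $p_e/12-1$ members of each residue class modulo $6$. If $z^e(j+q)=z^e(j)$ holds on two disjoint progressions of this kind in $[0,3p_e)$, then
$$d_e(q)\ge\frac{p_e/6-2}{3p_e}\ge\frac1{18}-\frac1p.$$

If $q\le p_e/2$, then $j$ and $j+q$ both lie in $I_1$ for an interval of at least $p_e/2$ values of $j$. Since $v=2$ on four residue classes, $v(j)=v(j+q)=2$ on at least two. This gives two progressions.

If $p_e/2\le q\le3p_e/2$, then each $I_i\cap(I_{i+1}-q)$ has at least $p_e/2$ elements. For $i=0,1,2$, the pair $(z^e(j),z^e(j+q))$ on this interval is respectively
$$(u(j),v(j+q)),\qquad(v(j),u(j+q-1)),\qquad(u(j-1),u(j+q-3e)).$$
If $q\not\equiv0,1\pmod6$, the first pair is $(2,2)$ for $j\equiv5$, and the second is $(2,2)$ for $j\equiv-q$. If $q-e$ is odd, the third pair is $(0,0)$ for all odd $j$. So we have two progressions unless $q\equiv e\pmod 6$, which proves the claim. ∎

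Identify $G$ with its image in $O(2)$ under the irreducible two-dimensional representation. For a $2\times2$ matrix $M$ put $\chi(M)=\frac12\operatorname{tr}M$. Then $|\chi(M)|\le\|M\|$, and $\chi(g)=\frac12(\#\operatorname{Fix}g-1)$ for $g\in G$.

Put $D=3p(p+1)$, and for $q\ge0$ define
$$N_q=\frac1{2D}\sum_{e=0}^1\ \sum_{0\le j<D-q}\pi^e_{j+q}(\pi^e_j)^{-1}.$$
Then
$$\|N_q\|\le1,\qquad\chi(N_q)\ge-\frac{11}{24}-\frac3p.\tag{1}$$
Indeed, the periodic sequence $j\mapsto\chi(\pi^e_{j+q}(\pi^e_j)^{-1})$ has mean $\frac12(3d_e(q)-1)$. By Lemma 1(c), the average of the two means is at least $-\frac{11}{24}-\frac3{4p}$. Incomplete periods contribute an error of at most $\frac32\cdot\frac{3(p+1)}D=\frac3{2p}$.

### 2.2. Partial cocycles

Fix a flat-roof sequence of towers for $S$. A *partial cocycle* is a measurable map $\psi:Y\to G\cup\{0\}$, where the zero matrix means "not yet defined". For $k\ge0$ put
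$$\psi^{(k)}(y)=\psi(S^{k-1}y)\cdots\psi(y),\qquad C_\psi(k)=\int\chi(\psi^{(k)})\,dm,$$
with $\psi^{(0)}=I$. The next lemma fills in the undefined values along a tower so that the correlations become nearly scalar matrices.

**Lemma 2.** *Suppose $m(\psi=0)>0$, and let $\eta>0$. For every sufficiently late tower $(B,L)$ there are $g_0,\dots,g_{L-1}\in G$ such that:*

(a) *$\sum_{i<L-1}m\{y\in S^iB:\psi(y)\notin\{0,g_{i+1}g_i^{-1}\}\}<\eta$;*

(b) *for all $|r|\le L$, the matrix $M_r=\frac1L\sum_{i:\ 0\le i,\,i+r<L}g_i^{-1}g_{i+r}$ satisfies*
$$\|M_r-(1-|r|/L)\,C_\psi(|r|)\,I\|<\eta.$$

*Proof.* Limits are taken along the sequence of towers. Choose $w_i\in G\cup\{0\}$ so that $\psi=w_i$ on $S^iB$, apart from a set of total measure $o(1)$. This remains true if we reset $w_i=0$ whenever $\lfloor\sqrt L\rfloor$ divides $i+1$, and we do so. Put
$$c_r=\frac1L\sum_{0\le i<L-r}\chi(w_{i+r-1}\cdots w_i).$$
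For fixed $r$ we have $c_r\to C_\psi(r)$. For fixed $r_0$, both $|c_r|$ and $|C_\psi(r)|$ are at most $m(\psi^{(r_0)}\ne0)+o(1)$, uniformly in $r\ge r_0$. By ergodicity, $m(\psi^{(r_0)}\ne0)\to0$ as $r_0\to\infty$. Therefore
$$\max_{0\le r\le L}|c_r-(1-r/L)C_\psi(r)|\to0.\tag{2}$$

Choose $g_0$ uniformly at random. Put $g_{i+1}=w_ig_i$ if $w_i\neq0$, and otherwise choose $g_{i+1}$ uniformly and independently of the past. For late towers, every outcome satisfies (a).

Let $W=w_{i+r-1}\cdots w_i$. If $W\ne0$, Schur's lemma gives
$$\mathbb E\,g_i^{-1}g_{i+r}=\mathbb E\,g_i^{-1}Wg_i=\chi(W)I.$$
If $W=0$, then $g_i$ and $g_{i+r}$ are independent and uniform, so the expectation is $0$. Thus $\mathbb EM_r=c_rI$.

Each independent choice governs an interval of $\ell\le\sqrt L$ indices, and changing it changes each entry of $M_r$ by at most $4\ell/L$. The squares of these bounds sum to at most $16/\sqrt L$. By the bounded differences inequality [M], a given entry deviates from its mean by more than $s$ with probability at most $2\exp(-s^2\sqrt L/8)$.

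A union bound over the $4(L+1)$ entries, together with (2), gives an outcome satisfying (b) for $r\ge0$. Finally, $M_{-r}$ is the transpose of $M_r$. ∎

### 2.3. The inductive step

For $\varphi:Y\to G$ write $T_\varphi(y,a)=(Sy,\varphi(y)a)$. For a partition $\mathcal P$ of $Y$, let $\widehat{\mathcal P}$ be the partition of $X$ by $\mathcal P$ and by colour.

**Proposition 3.** *Let $\psi$ be a partial cocycle with $m(\psi=0)>0$ and $\inf_kC_\psi(k)\ge-\beta$, where $\frac{11}{24}\le\beta\le\frac12$. Let $0<\varepsilon<1$, and let $\mathcal P$ be a finite partition of $Y$. There are a partial cocycle $\psi'$ and a number $\delta>0$ such that:*

(i) *$0<m(\psi'=0)<\varepsilon$ and $m(\psi\ne0,\ \psi'\ne\psi)<\varepsilon$;*

(ii) *$\inf_kC_{\psi'}(k)\ge-\beta-\varepsilon$;*

(iii) *if $\varphi:Y\to G$ satisfies $m(\psi'\ne0,\ \varphi\ne\psi')<\delta$, then $T_\varphi$ has a tower that $\varepsilon$-approximates $\widehat{\mathcal P}$.*

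*Proof.* Put $\eta=\varepsilon/7$. Choose a multiple $p$ of $6$ with $3/p<\eta$, and use the notation of §2.1. Choose a tower $(B,L)$ so late that Lemma 2 applies, the tower $\eta$-approximates $\mathcal P$, and
$$1/L<\eta,\qquad D\,m(B\setminus S^{-L}B)<\eta\,m(B).$$

Apply Rokhlin's lemma to the induced map $S_B$. It gives an $S_B$-tower of height $D$ covering more than a fraction $1-\eta$ of $B$. From its base, delete the points whose first $D$ iterates under $S_B$ (starting with the point itself) meet $B\setminus S^{-L}B$. This deletes measure at most $m(B\setminus S^{-L}B)$. The remaining set $A$ is the base of an $S$-tower of height $DL$, with
$$S^{jL}A\subset B\quad(0\le j<D),\qquad\vartheta:=DL\,m(A)>1-3\eta.$$

Split $A$ into sets $A_0,A_1$ of equal measure. For $t=jL+i$ with $0\le j<D$ and $0\le i<L$, put $\Gamma^e_t=g_i\pi^e_j$. Define
$$\psi'=\Gamma^e_{t+1}(\Gamma^e_t)^{-1}\quad\text{on }S^tA_e\qquad(0\le t<DL-1),$$
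and put $\psi'=0$ elsewhere.

*Proof of (i).* The set $\{\psi'=0\}$ consists of the top level and the complement of the tower over $A$, so its measure lies in $(0,4\eta)$. Inside that tower, $\psi'=g_{i+1}g_i^{-1}$ on $S^iB$ for $i<L-1$. Lemma 2(a) therefore gives $m(\psi\ne0,\ \psi'\ne\psi)<5\eta$.

*Proof of (ii).* We have $C_{\psi'}(0)=1$. Let $k=qL+r\ge1$ with $0\le r<L$. On $S^tA_e$ with $t+k<DL$, we have $\psi'^{(k)}=\Gamma^e_{t+k}(\Gamma^e_t)^{-1}$. Everywhere else $\psi'^{(k)}=0$.

If $t=jL+i$ and $i+r<L$, cyclicity of the trace gives
$$\chi\big(\Gamma^e_{t+k}(\Gamma^e_t)^{-1}\big)=\chi\big(g_i^{-1}g_{i+r}\cdot\pi^e_{j+q}(\pi^e_j)^{-1}\big).$$
If $i+r\ge L$, the same holds with $(r-L,q+1)$ in place of $(r,q)$. Summing over $e,j,i$ gives the exact formula
$$C_{\psi'}(k)=\vartheta\,\big[\chi(M_rN_q)+\chi(M_{r-L}N_{q+1})\big].$$
By Lemma 2(b), the bracket is at least
$$\Big(1-\frac rL\Big)C_\psi(r)\,\chi(N_q)+\frac rL\,C_\psi(L-r)\,\chi(N_{q+1})-2\eta.$$
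By the hypothesis and (1), all values of $C_\psi$ and all the numbers $\chi(N_q)$ lie in $[-\beta-\eta,1]$. This interval is closed under multiplication. Hence $C_{\psi'}(k)\ge-\beta-3\eta$.

*Proof of (iii).* Take $\delta=\eta\,m(A)$. Let $A'_e$ be the set of $y\in A_e$ with $\varphi(S^ty)=\psi'(S^ty)$ for all $0\le t<DL-1$. Then $m(A\setminus(A'_0\cup A'_1))<\delta$. For $y\in A'_e$, $a\in\mathbb Z/3$ and $t=jL+i<DL$,
$$T_\varphi^t(y,\Gamma^e_0a)=\big(S^ty,\ g_i(z^e(j+ap_e))\big).\tag{3}$$
The six pairs $(e,a)$ thus give six disjoint $T_\varphi$-towers of height $DL$, of total measure greater than $1-4\eta$.

From the tower $(e,a)$, cut out the segments of height $3pL$ that start at the levels $jL$ with
$$j+ap_e\equiv0\pmod{3p_e},\qquad0\le j\le D-3p.$$
These segments are disjoint, and there are at least $p-1$ of them. So they omit a fraction at most $2/(p+1)<\eta$ of the tower.

Place all the segments from all six towers side by side. They form one tower of height $3pL$ and measure greater than $1-5\eta$. By (3) and Lemma 1(b), its level $jL+i$ lies in
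$$S^iB\times\{g_i(z^0(j))\}$$
unless $j\in\{p,2p,2p+1\}$. The exceptional levels have total measure less than $\eta$. Since $(B,L)$ $\eta$-approximates $\mathcal P$, the new tower $7\eta$-approximates $\widehat{\mathcal P}$. ∎

### 2.4. Proof of Theorem A

Let $\mathcal P_n$ be increasing finite partitions generating the $\sigma$-algebra of $Y$. Start with $\psi_0=0$ and $\beta_0=\frac{11}{24}$. Apply Proposition 3 successively to $(\psi_{n-1},\beta_{n-1},\varepsilon_n,\mathcal P_n)$ to obtain $\psi_n$ and $\delta_n$, and put $\beta_n=\beta_{n-1}+\varepsilon_n$. At each step choose
$$0<\varepsilon_n<2^{-n}\min\{\tfrac1{240},\delta_1,\dots,\delta_{n-1}\}.$$

By (i) and the Borel–Cantelli lemma, for almost every $y$ the sequence $\psi_n(y)$ is eventually equal to some $\varphi(y)\in G$. Moreover,
$$m(\psi_n\ne0,\ \varphi\ne\psi_n)\le\sum_{j>n}\varepsilon_j<\delta_n.$$
By (iii), $T=T_\varphi$ has rank one. In particular it is ergodic.

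By (ii) and bounded convergence, $C_\varphi(k)\ge-\frac{11}{24}-\frac1{240}=-\frac{37}{80}$ for all $k\ge0$. The probability that $x$ and $T^{\pm k}x$ have the same colour is therefore
$$\frac13\int\#\operatorname{Fix}\varphi^{(k)}\,dm=\frac{1+2C_\varphi(k)}3\ge\frac1{40}.$$
This proves assertion 2.

Suppose $\nu$ is not ergodic. Let $Z$ be an invariant set of pairs of distinct points in a common fibre, with $0<\nu(Z)<1$. The number of $x'$ with $(x,x')\in Z$ is a $T$-invariant function of $x$ with values in $\{0,1,2\}$, so it equals $1$ almost everywhere. The same holds with the coordinates exchanged.

Thus $Z$ is the graph of a transformation that permutes each fibre, commutes with $T$, and changes every colour. By King's weak closure theorem it is a weak limit of powers of $T$. This contradicts assertion 2, so $\nu$ is ergodic.

Finally, let $f$ be an eigenfunction of $T$ with $|f|=1$. The function $f(x)\overline{f(x')}$ is invariant, hence equal $\nu$-almost everywhere to a constant $\zeta$. For distinct $a,b,c$ we get $f(y,a)=\zeta f(y,c)=f(y,b)$. So $f$ is an eigenfunction of $S$, and $T$ is weakly mixing whenever $S$ is. ∎

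## 3. Two criteria for weak closure

From now on $(X,\mu,T)$ is any rank-one transformation. We use cutting-and-stacking towers $(B_n,h_n)$, so that
$$B_n=\bigsqcup_{0\le l<r_n}T^{c_{n,l}}B_{n+1},\qquad c_{n,0}<c_{n,1}<\cdots.$$
A *level function* is a linear combination of indicators of levels of one tower. Level functions are dense in $L^2$.

Write $Tf=f\circ T$. Let $\mathcal W$ be the weak operator closure of $\{T^k\}$. It is a semigroup, since multiplication is separately continuous.

An ergodic self-joining $\nu$ defines the operator $Pf(x)=\mathbb E_\nu[f(y)\mid x]$, and $\nu$ is a limit of off-diagonals exactly when $P\in\mathcal W$. Since $T$ has simple spectrum, $P$ is a function of $T$ and hence is normal. Put
$$H=\overline{\operatorname{ran}P}=\overline{\operatorname{ran}P^*}=\overline{\operatorname{ran}P^2}.$$

Let $\ell_n(x)$ be the level of $x$ in tower $n$, with $\ell_n=0$ off the tower. Put $\theta_n=\ell_n/h_n\in\mathbb T=\mathbb R/\mathbb Z$, and write $\|\alpha\|$ for the distance from $\alpha\in\mathbb T$ to $0$. The increment $\theta_n\circ T-\theta_n$ equals $1/h_n$ on the tower and $0$ off it. Consequently
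$$\theta_n\circ T^k-\theta_n-k/h_n\to0\quad\text{in measure, uniformly for }|k|\le2h_n.\tag{4}$$

**Selection of orbits.** Let $\rho$ be an ergodic joining of $N+1$ copies of $T$, with coordinates $\omega=(x,y_1,\dots,y_N)$. Let $\alpha\in\mathbb T$, and suppose that
$$\limsup_n\rho\{\|\theta_n(y_i)-\theta_n(x)-\alpha\|<\varepsilon\text{ for all }i\}>0\quad\text{for every }\varepsilon>0.\tag{5}$$
Fix countably many bounded functions $\Phi$ of $\omega$. Along a subsequence of $n$, we can choose points $\omega=\omega_n$ such that:

* **(T1)** $\theta_n(y_i)-\theta_n(x)\to\alpha$ for each $i$;
* **(T2)** each coordinate spends $o(h_n)$ of the times in $[-4h_n,4h_n]$ outside tower $n$;
* **(T3)** for each $\Phi$, its sum along the orbit of $\omega$ over an interval $I\subset[-4h_n,4h_n]$ is $|I|\int\Phi\,d\rho+o(h_n)$, uniformly in $I$.

Indeed, the errors in (T2) and (T3), divided by $h_n$, tend to $0$ in measure, by Markov's inequality and the ergodic theorem.

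The first criterion is essentially known; compare [JRR].

**Lemma 4.** *If $P\notin\mathcal W$, there is $\delta\in(0,\frac14)$ with $\nu\{\|\theta_n(y)-\theta_n(x)\|<\delta\}\to0$.*

*Proof.* Otherwise (5) holds with $\rho=\nu$ and $\alpha=0$. Select orbits for the functions $\Phi=g(x)f(y)$, where $f,g$ are level functions with rational values. By (T1) and (T2), $x$ and $y$ make complete passes through the tower whose starting times differ by $o(h_n)$. On the common part of these passes, $\ell_n(y)-\ell_n(x)$ is a constant $k_n=o(h_n)$.

The average of $\Phi$ over that common part is $\langle T^{k_n}f,g\rangle+o(1)$. By (T3) it tends to $\langle Pf,g\rangle$. Hence $T^{k_n}\to P$, a contradiction. ∎

The second criterion extends King's flat-roof theorem. It requires periodicity only on the range of $P$.

**Lemma 5.** *Suppose that along a subsequence there are integers $t_n$ with $t_n/h_n\to1$ and $T^{t_n}f\to f$ for all $f\in H$. Then $P\in\mathcal W$.*

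*Proof.* The functions with $T^{t_n}f\to f$ form $L^2(\mathcal F)$ for a factor $\mathcal F$. Since this space contains $H$, we have $P=E_{\mathcal F}PE_{\mathcal F}$, where $E_{\mathcal F}$ is conditional expectation.

*Step 1: approximation on $\mathcal F$.* Let $f$ be real, bounded and $\mathcal F$-measurable. Choose uniformly bounded $f_n:\mathbb Z/t_n\to\mathbb R$ with $\|f-f_n(\ell_n)\|_1\to0$. Then
$$\max_{0\le j<t_n}\|T^jf-f_n(\ell_n+j)\|_1\to0.$$
To see this, let $x$ lie in the tower. If $\ell_n(x)+j<h_n$, then $T^jx$ has level $\ell_n(x)+j$. If $\ell_n(x)+j\ge t_n$, then $T^{j-t_n}x$ has level $\ell_n(x)+j-t_n$, and we use $\|T^{t_n}f-f\|_1\to0$. The remaining points have measure $o(1)$.

Let $g$ be another such function, and put $b_n(k)=t_n^{-1}\sum_if_n(i+k)g_n(i)$. Then $\langle T^kf,g\rangle=b_n(k)+o(1)$, uniformly for $0\le k<t_n$. Let $k_n(x,y)\in[0,t_n)$ be the residue of $\ell_n(y)-\ell_n(x)$ modulo $t_n$. We also have
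$$\frac1{t_n}\sum_{0\le j<t_n}f(T^jy)g(T^jx)-b_n(k_n(x,y))\to0\quad\text{in }L^1(\nu).$$
By the ergodic theorem, $\langle T^{k_n(x,y)}f,g\rangle\to\langle Pf,g\rangle$ in $\nu$-measure. A diagonal argument gives $Q\in\mathcal W$ whose joining $\rho$ agrees with $\nu$ on $\mathcal F\otimes\mathcal F$.

*Step 2: isometric extensions.* The Furstenberg–Zimmer structure theorem [G, Chapters 9–10] gives a factor $\mathcal D\supset\mathcal F$ with two properties. It is reached from $\mathcal F$ by a transfinite sequence of isometric extensions and inverse limits, and $\mu\times_{\mathcal D}\mu$ is ergodic. We show by induction that $\rho=\nu$ on $\mathcal D\otimes\mathcal D$. Limit steps are clear.

Suppose equality holds for a factor $\mathcal F'\supset\mathcal F$. Let $\mathcal F''$ be a skew product over $\mathcal F'$ whose fibre is a homogeneous space $K/K_0$ of a compact group. On $\mathcal F''\otimes\mathcal F''$, the measures $\rho$ and $\nu$ are invariant for a skew product with fibre $(K/K_0)^2$, and they have the same base measure. Since $P=E_{\mathcal F'}PE_{\mathcal F'}$, the fibre measures of $\nu$ are Haar.

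Convolve the fibre measures of $\rho$ with a continuous conjugation-invariant probability density on $K^2$. The result is invariant and absolutely continuous with respect to the ergodic measure $\nu$, so it equals $\nu$. Letting the density run through an approximate identity gives $\rho=\nu$ on $\mathcal F''\otimes\mathcal F''$. (This is Furstenberg's relative unique ergodicity.)

It follows that $E_{\mathcal D}QE_{\mathcal D}=P$.

*Step 3: $E_{\mathcal D}\in\mathcal W$.* The operator $E_{\mathcal D}$ corresponds to the ergodic joining $\mu\times_{\mathcal D}\mu$. Given $\delta>0$, partition $\mathbb T$ into $q$ arcs shorter than $\delta$, and let $A_1,\dots,A_q$ be their preimages under $\theta_n$. Then
$$\sum_i(\mu\times_{\mathcal D}\mu)(A_i\times A_i)\ge\sum_i\mu(A_i)^2\ge1/q.$$
Lemma 4 gives $E_{\mathcal D}\in\mathcal W$. Since $\mathcal W$ is a semigroup, $P\in\mathcal W$. ∎

## 4. Proof of Theorem B

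Let $\nu$ be relatively weakly mixing, and suppose $P\notin\mathcal W$. Pass to a subsequence along which the law of $\theta_n(y)-\theta_n(x)$ converges. Let $\alpha$ be a point of the support of the limit that is nearest to $0$. This extremal choice is modelled on the proof of the weak closure theorem [K86], [JRR]. By Lemma 4 we may take $\alpha\in(0,1)$.

For an arc $I\subset\mathbb T$, say that $u_n\to0$ *on* $I$ if $\int_{\{\theta_n\in I\}}|u_n|^2\,d\mu\to0$. Put $J=[0,1-\alpha]$ and $J'=[1-\alpha,1]$.

**Claim.** *Along a subsequence there are integers $t_n=h_n+o(h_n)$, and averages $A_n$ of powers $T^k$ with $k=\alpha h_n+o(h_n)$ uniformly, with the following property. Put $A'_n=T^{-t_n}A_n$. Then for all $f\in L^2$,*
$$(A_n-P)f\to0\text{ on }J,\qquad(A'_n-P)f\to0\text{ on }J'.\tag{6}$$

*Proof.* Let $\nu_N$ be the law of $(x,y_1,\dots,y_N)$, where each $(x,y_i)$ has law $\nu$ and the $y_i$ are conditionally independent given $x$. Relative weak mixing implies that $\nu_N$ is ergodic [G, Chapter 9]. It satisfies (5) by Jensen's inequality. Select orbits for the functions
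$$\Phi=\Big|\frac1N\sum_if(y_i)-g(x)\Big|^2,$$
where $f,g$ are level functions with rational values.

Let $s-t_n\le0<s$ be consecutive times at which $x$ visits $B_n$. By (T1) and (T2), $t_n=h_n+o(h_n)$, and at time $s$ each $y_i$ is at a level $k_i=\alpha h_n+o(h_n)$. Put $A_n=N^{-1}\sum_iT^{k_i}$. Then:

* for $0\le j<h_n-\max k_i$, at time $s+j$ the point $x$ is at level $j$ and $y_i$ is at level $j+k_i$;
* for $t_n-\min k_i\le j<h_n$, at time $s-t_n+j$ the point $x$ is at level $j$ and $y_i$ is at level $j+k_i-t_n$.

Applying (T3) to these two time intervals gives
$$\int_{\{\theta_n\in J\}}|A_nf-g|^2d\mu\to(1-\alpha)\int\Phi\,d\nu_N,\qquad\int_{\{\theta_n\in J'\}}|A'_nf-g|^2d\mu\to\alpha\int\Phi\,d\nu_N.$$
By density, these limits hold for all real $f,g\in L^2$. For $g=Pf$, conditional independence gives $\int\Phi\,d\nu_N\le\|f\|_2^2/N$. A diagonal argument with $N\to\infty$ proves the claim. ∎

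If $\alpha>\frac12$, exchange the names of $(A_n,J)$ and $(A'_n,J')$. In either case $J'$ now has length $\|\alpha\|$. By the choice of $\alpha$, and since $\theta_n$ is asymptotically uniform,
$$\nu\{\theta_n(x)\in J',\ \theta_n(y)\in J'\}\to0.$$
Therefore, if $u_n$ is uniformly bounded and tends to $0$ on $J$, then $Pu_n\to0$ on $J'$.

Apply this to $u_n=(A_n-P)f$ with $f$ bounded. Then $Pu_n=(A_n-P)Pf$ tends to $0$ on $J'$, and it tends to $0$ on $J$ by (6). Hence $A_n\to P$ strongly on $H$.

Next put $C_n=A'_n-P$. Suppose $I$ is an arc on which $C_nf\to0$ for all $f\in H$. By (6), $J'$ is such an arc. For bounded $f\in H$, we have in $L^2$
$$C_nPf=C_nA_nf+o(1)=A_nC_nf+o(1).$$
By (4), the right side tends to $0$ on $I-\alpha$. These functions $Pf$ are dense in $H$, so $I-\alpha$ is again such an arc. Finitely many translates of $J'$ by multiples of $-\alpha$ cover $\mathbb T$. Hence $A'_n\to P$ strongly on $H$ as well.

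Since $A'_n=T^{\mp t_n}A_n$, it follows that $T^{t_n}Pf\to Pf$ for $f\in H$. So $T^{t_n}$ tends strongly to the identity on $H$. Lemma 5 gives $P\in\mathcal W$, a contradiction. ∎

## 5. Proof of Theorem C

Suppose $\nu$ is ergodic and $P\notin\mathcal W$. Write $\mathrm e(\xi)=\exp(2\pi i\xi)$. In the spectral representation of $T$, the operator $P$ is multiplication by a Borel function $\lambda$ on $\mathbb T$ with $|\lambda|\le1$. The space $H$ is the spectral subspace of $E=\{\lambda\ne0\}$.

Let $\sigma_n$ be the spectral measure of $\mu(B_n)^{-1/2}1_{B_n}$. Then $\sigma^*=\sum_n2^{-n}\sigma_n$ has maximal spectral type, and we have the usual Riesz product relation
$$\sigma_n=r_n|Q_n|^2\sigma_{n+1},\qquad Q_n(\xi)=\frac1{r_n}\sum_l\mathrm e(c_{n,l}\xi).\tag{7}$$
Also $\widehat\sigma_n(k)=0$ for $0<|k|<h_n$. Integrating a Fejér kernel therefore gives
$$\sigma_n(I)\le3/h_n\quad\text{for every arc }I\text{ of length at most }1/h_n.\tag{8}$$

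Take $\delta$ from Lemma 4, and put $Z_k=\{(x,y):x\in B_n,\ T^ky\in B_n\}$. The sets $(T\times T)^jZ_k$ with $|k|<\delta h_n$ and $\delta h_n\le j<(1-\delta)h_n$ are disjoint, and they lie in the set of Lemma 4. Since $\nu(Z_k)=\mu(B_n)\int\mathrm e(k\xi)\lambda\,d\sigma_n$, we obtain
$$\sum_{|k|<\delta h_n}\Big|\int\mathrm e(k\xi)\lambda(\xi)\,d\sigma_n(\xi)\Big|\to0.\tag{9}$$

Let $\tau_n,\tau'_n$ be independent copies of the first return time to $B_n$. We have $\tau_n\ge h_n$, and Kac's lemma gives $\mathbb E(\tau_n-h_n)=o(h_n)$. Define
$$V_n(\xi)=\mathbb E\,|\mathrm e(\tau_n\xi)-\mathrm e(\tau'_n\xi)|.$$

By hypothesis, there is an infinite set $\mathcal N$ of indices such that, for each fixed $j\ge0$, we have $r_{n+j}\le R$ for all large $n\in\mathcal N$. In particular $h_{n+j}/h_n$ is bounded along $\mathcal N$ for fixed $j$. Thin out $\mathcal N$ so that all the inner limits below exist. We will prove
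$$\lim_{j\to\infty}\ \lim_{n\in\mathcal N}\int_EV_{n+j}\,d\sigma_{n_0}=0\quad\text{for every }n_0.\tag{10}$$

Fix $n_0$ and put $\sigma=\sigma_{n_0}$. By (7), $\sigma=|w_n|^2\sigma_n$, where $w_n$ is a trigonometric polynomial with frequencies in $[0,h_n)$ and $\int_0^1|w_n|^2=1$.

**Step 1: rescaling.** Partition $\mathbb T$ into $h_n$ equal arcs. Let $I_n(\xi)$ be the arc containing $\xi$. For an integer $U\ge1$, let $I^U_n(\xi)$ be the union of the $2U+1$ arcs centred on it. For any finite measure $\kappa$, summing over the arcs gives
$$\int\frac{\kappa(I^U_n(\xi))}{\sigma(I_n(\xi))}\,d\sigma(\xi)\le(2U+1)\,\kappa(\mathbb T).\tag{11}$$

Given $\xi$, let $\tilde\sigma_n$ be $h_n$ times the image, under $\eta\mapsto h_n(\eta-\xi)$, of the periodic lift of $\sigma_n$ to $\mathbb R$. By (8), it gives mass at most $3$ to each unit interval. Put
$$\lambda_n(u)=\lambda(\xi+u/h_n),\qquad W_n(u)=\frac{w_n(\xi+u/h_n)}{\sqrt{h_n\,\sigma(I_n(\xi))}}.$$
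The function $W_n$ is entire, and $|W_n|^2\tilde\sigma_n$ is the rescaling of $\sigma/\sigma(I_n(\xi))$. For each $U$, as functions of $\xi$:

(a) $\int_{-U}^U\int_{-1}^1|W_n(u+iv)|^2\,dv\,du$ is bounded in $L^1(\sigma)$, uniformly in $n$;

(b) $\int_{-U}^U|\lambda_n-\lambda(\xi)|\,|W_n|^2\,d\tilde\sigma_n\to0$ in $\sigma$-measure.

For (a), apply (11) to the measure with density $\int_{-1}^1|w_n(\eta+iv/h_n)|^2dv$. By Parseval's identity, its mass is at most $2\exp(4\pi)$.

For (b), take a continuous $\lambda'$ close to $\lambda$ in $L^1(\sigma)$, and put $\kappa=|\lambda-\lambda'|\sigma$. The expression in (b) is at most
$$\frac{\kappa(I^U_n(\xi))}{\sigma(I_n(\xi))}+\frac{\sigma(I^U_n(\xi))}{\sigma(I_n(\xi))}\big(|\lambda(\xi)-\lambda'(\xi)|+o(1)\big),$$
which is small in measure by (11).

Fix $\varepsilon>0$. By Markov's inequality and a diagonal argument, for large $n$ there are sets $G_n\subset E$ with $\sigma(E\setminus G_n)<\varepsilon$ and the following properties. Uniformly on $G_n$, we have $|\lambda|\ge c$ for a constant $c>0$, each expression (a) is bounded, and each expression (b) tends to $0$.

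**Step 2: the rescaled measures develop an atom.** Take any points $\xi=\xi_n\in G_n$ along a subsequence of $\mathcal N$. By (a), the $W_n$ form a normal family on the strip $|\operatorname{Im}u|<1$. Pass to a subsequence on which $W_n\to W$ locally uniformly, and on which, vaguely,
$$\tilde\sigma_n\to\tilde\sigma,\qquad|\lambda_n-\lambda(\xi_n)|\,\tilde\sigma_n\to\zeta\le2\tilde\sigma.$$
Since $\int_{[-1,1]}|W_n|^2d\tilde\sigma_n\ge1$, the holomorphic function $W$ is not identically zero. By (b), $|W|^2\zeta=0$. Thus $\zeta$ is carried by the discrete set of real zeros of $W$.

Let $F(u)=\int_{-\delta}^{\delta}(1-|s|/\delta)\,\mathrm e(su)\,ds$. This function is nonnegative and is $O(u^{-2})$ at infinity. Poisson summation, the vanishing of $\widehat\sigma_n(k)$ for $0<|k|<h_n$, and (9) give
$$\int F\,d\tilde\sigma_n=1,\qquad\int F\lambda_n\,d\tilde\sigma_n\to0.$$
Hence $\int F\,d\zeta\ge c$, so $\zeta\ne0$. It follows that $\tilde\sigma$ has an atom, say of mass $a>0$ at $u_0$.

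**Step 3: the atom controls return times.** Put $\eta_n=\xi_n+u_0/h_n$ and
$$\gamma_k(\eta)=\max_{l,l'}|\mathrm e(c_{k,l}\eta)-\mathrm e(c_{k,l'}\eta)|.$$
Then $|Q_k|^2\le1-\gamma_k^2/r_k^2$. Pass to a subsequence on which $\gamma_{n+j}(\eta_n)$ converges, say to $\bar\gamma_j$, for every $j$.

Fix $N$. Apply (7) $N$ times, and then (8) for $\sigma_{n+N}$, to the arc of radius $s/h_n$ about $\eta_n$, with $s>0$ small. We have $h_n\prod_{j<N}r_{n+j}\le h_{n+N}$, and the polynomials involved have degree $O_N(h_n)$. Letting $n\to\infty$ gives
$$a\le3\prod_{j<N}(1-\bar\gamma_j^2/R^2)+O_N(s).$$
Let $s\to0$ and then $N\to\infty$. Since $a>0$, we conclude that $\bar\gamma_j\to0$.

A random point of $B_k$ has independent uniform column indices $l_0,l_1,\dots$ at stages $k,k+1,\dots$. The return map adds one with carry, producing indices $l'_i$, and
$$\tau_k=\sum_i(c_{k+i,l'_i}-c_{k+i,l_i}).$$
Index $i$ changes with probability at most $2^{-i}$. Therefore $V_k\le2\sum_{i\ge0}2^{-i}\gamma_{k+i}$. Also, for fixed $j$,
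$$|V_{n+j}(\xi_n)-V_{n+j}(\eta_n)|\le\frac{2\pi|u_0|}{h_n}\,\mathbb E|\tau_{n+j}-\tau'_{n+j}|\to0.$$
So $\limsup_nV_{n+j}(\xi_n)\le2\sum_i2^{-i}\bar\gamma_{j+i}$, which tends to $0$ as $j\to\infty$.

We have shown that every subsequential limit in $[0,2]^{\mathbb N}$ of $(V_{n+j}(\xi_n))_{j\ge0}$, with $n\in\mathcal N$ and $\xi_n\in G_n$, is a null sequence. Consider the images of $\sigma|_{G_n}$ under $\xi\mapsto(V_{n+j}(\xi))_j$. Any weak limit point of these measures is supported on such subsequential limits. Bounded convergence now gives
$$\limsup_{j\to\infty}\ \lim_{n\in\mathcal N}\int_EV_{n+j}\,d\sigma\le2\varepsilon.$$
This proves (10).

**Step 4: conclusion.** By (10), there is a sequence of indices $n\to\infty$ along which $\int_EV_n\,d\sigma^*\to0$. Fixing suitable values $t_n$ of $\tau'_n$, we obtain
$$t_n/h_n\to1,\qquad\mathbb E\int_E|\mathrm e((t_n-\tau_n)\xi)-1|\,d\sigma^*(\xi)\to0.$$
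Hence $\mathbb E\|T^{t_n-\tau_n}f-f\|_2^2\to0$ for every $f\in H$.

Suppose $x$ lies at level $j$ above a base point with return time $\tau_n$. Then $T^{t_n}x$ lies at level $j+t_n-\tau_n$, provided this number is in $[0,h_n)$. The level $j$ is independent of $\tau_n$, and $\mathbb E|t_n-\tau_n|=o(h_n)$. Thus
$$\|T^{t_n}f-f\|_2^2=\mathbb E\|T^{t_n-\tau_n}f-f\|_2^2+o(1)$$
for level functions $f$, and by density for all $f\in L^2$. So $T^{t_n}f\to f$ for all $f\in H$. Lemma 5 gives $P\in\mathcal W$, a contradiction. ∎

**A remaining question.** The transformations of Theorem A have a rigid factor, so they are not mildly mixing. We do not know whether a mildly mixing counterexample exists. By Theorems B and C, its joining could not be relatively weakly mixing, and none of its cutting-and-stacking constructions could have arbitrarily long runs of bounded cuts.
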